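# Isospectral sets of Schrödinger and Dirac operators on the line with discrete spectrum are path connected

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gesztesy and Simon asked whether the set of potentials on $\mathbb R$ with the spectrum of the harmonic oscillator is connected. We prove that it is path connected in the class $C^\infty$, in $L^2_{\rm loc}$, and in every integer-order local Sobolev class between them. The same holds for every purely discrete spectrum bounded from below, and for Dirac operators with any purely discrete spectrum. Nothing is assumed about the potentials at infinity.

## 1. Introduction

Brunnhuber, Eckhardt, Kostenko and Teschl [3] developed Weyl theory for Dirac operators with two singular endpoints. Following [8], they proved under growth hypotheses that a discrete spectrum and its norming constants determine the operator. Such uniqueness theorems do not describe the set of all operators with a given spectrum.

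The basic question about this set was posed by Gesztesy and Simon [10]. Is the set of $V$ with
$$\operatorname{spec}(-d^2/dx^2+V)=\{1,3,5,\dots\}\quad\text{in }L^2(\mathbb R)$$
connected? They asked this for all $V$, for $V\in C^k$, and for $V\in C^\infty$. For general spectra they suggested that there might be two components. As a test case, they asked whether $\ln(|x|+1)+e^x$ can be joined isospectrally to its mirror image.

The best previous results known to me are the following.

* McKean–Trubowitz [14], Levitan [12] and Chelkak–Kargaev–Korotyaev [4] describe the isospectral potentials that are decaying perturbations of $x^2$. This gives connectedness in those classes, which do not contain the translates of $x^2$.
* Gesztesy and Simon [10] prove path connectedness on a half-line, where spectral measures form a convex set. They explain that this convexity fails on the line.
* Eckhardt [7] solves an inverse problem with two singular endpoints when $\sum|\lambda_n|^{-1}<\infty$. This condition excludes the oscillator.

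For $\Sigma=\{\lambda_0<\lambda_1<\cdots\}$ with $\lambda_n\to\infty$, let $\mathcal M(\Sigma)$ be the set of real $V\in L^1_{\rm loc}(\mathbb R)$ for which $-d^2/dx^2+V$ is bounded below and has spectrum $\Sigma$. Give $\mathcal M_m(\Sigma)=\mathcal M(\Sigma)\cap W^{m,2}_{\rm loc}$ the topology of $W^{m,2}_{\rm loc}$. The case $m=\infty$ is $C^\infty(\mathbb R)$, with the topology used in [10].

**Theorem A.** *Let $m\in\{0,1,\dots,\infty\}$.*

1. *$\mathcal M_m(\Sigma)$ is path connected and locally path connected, and $\mathcal M_\infty(\Sigma)$ is dense in it.*
2. *For any $V_0,V_1\in\mathcal M(\Sigma)$ there is a continuous path $(0,1)\ni t\mapsto V_t\in\mathcal M_\infty(\Sigma)$ with $V_t\to V_j$ in $W^{-1,2}_{\rm loc}$ as $t\to j\in\{0,1\}$. If $V_j\in W^{m,2}_{\rm loc}$, the convergence at that endpoint can be taken in $W^{m,2}_{\rm loc}$.*

This answers the $C^\infty$ question of [10], for every discrete spectrum. It also settles the test case: that potential lies in $W^{1,2}_{\rm loc}$, so it is joined to its mirror image by a path that is continuous for locally uniform convergence.

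I do not prove continuity in $L^1_{\rm loc}$ at an endpoint outside $L^2_{\rm loc}$, or in $C^k$ at an endpoint outside $W^{k+1,2}_{\rm loc}$. For those endpoints, part 2 gives continuity in a weaker topology.

Theorem A follows from a result on Dirac operators. For complex $q\in L^2_{\rm loc}(\mathbb R)$ let
$$H_q=\begin{pmatrix}-i\partial_x&i\bar q\\-iq&i\partial_x\end{pmatrix}.$$
Up to a constant unitary matrix, this is the standard form of [3]. For a closed discrete $\Lambda\subset\mathbb R$, put $X_s=\{q\in W^{s,2}_{\rm loc}:\operatorname{spec}H_q=\Lambda\}$.

**Theorem B.** *For $s\in\{0,1,\dots,\infty\}$, the space $X_s$ is path connected and locally path connected. Any two of its points are joined by a path whose restriction to $(0,1)$ is a continuous path in $X_\infty$.*

**Method.** If the right half of an operator carries a negligible share of the high eigenvalues, its isospectral left halves form a large convex set (§4). Darboux transformations at far complex points bring a nearby potential into this form while changing it little on a given interval (§5). Undoing these transformations along paths leaves only finitely many possibilities (§6), which gives local connectedness (§7).

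The convexity argument extends that of [10]. The use of meromorphic inner functions is in the spirit of [13], and (4.1) is a Bernstein inequality of the type studied in [2].

## 2. Weyl functions

Write $z=k+iy$. For $z\in\mathbb C_+$ let $R_-^q(z,x)=f_1/f_2$, where $H_qf=zf$ and $f$ is square integrable at $-\infty$. Let $R_+^q=f_2/f_1$ for the solution square integrable at $+\infty$. Then
$$\partial_xR_-=\bar q+2izR_--qR_-^2,\qquad \partial_xR_+=q-2izR_+-\bar qR_+^2.\tag{2.1}$$
The reflection $q(x)\mapsto-\overline{q(-x)}$ exchanges the two. Solving (2.1) across a compact interval from a given initial function is called *propagation*.

A *Schur function* is an element of the unit ball of $H^\infty(\mathbb C_+)$. *Inner* means inner and meromorphic in $\mathbb C$; for such $E$ we have $(\arg E)'=|E'|$ on $\mathbb R$. The Smirnov class is denoted $N^+$. Convergence of analytic functions is locally uniform in $\mathbb C_+$. Convergence *up to $\mathbb R$* is locally uniform in the closed half-plane.

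We use four standard facts.

**(W1)** The $R_\pm^q(\cdot,x)$ are Schur functions and depend continuously on $q\in L^2_{\rm loc}$. They are the only solutions of (2.1) bounded by $1$ near $\pm\infty$. The spectrum is discrete exactly when both are inner, and it is then the *level set* $\{k:R_-R_+=1\}$.

Propagation is a Möbius map with entire coefficients, continuous under weak $L^2$ convergence of the potential. It preserves the equation $R_-R_+=1$ and, for real $z$, the unit circle. Propagating $R_-$ to the right, or $R_+$ to the left, preserves the Schur class.

**(W2)** For fixed $y$ and $|k|\to\infty$, propagation in these directions over a length $L$ sends $R$ to $e^{2izL}R+o(1)$. Hence $R_\pm^q(k+iy,x)\to0$ for $y>0$. If $p\in L^1(\mathbb R)$, then $R^p_\pm(\cdot,x)$ is continuous up to $\mathbb R$, has modulus less than $1$, vanishes at infinity, and depends continuously on $p$ in the supremum norm.

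If a function unimodular on $\mathbb R$ is propagated in either direction, an upper bound $\sigma(k)\ge1$ for the derivative of its argument becomes $C\sigma(k)$. Here $C$ depends only on $L$ and the $L^1$ norm of the potential. This follows by differentiating (2.1) in $k$.

**(W3)** Two Schur functions propagated in the Schur-preserving direction by the same potential, over a length $L$, differ by an element of $e^{2izL}H^\infty$. Conversely, if $R_+^q(\cdot,x)-R_+^p(\cdot,x)\in e^{2izL}H^\infty$, then $q=p$ on $(x,x+L)$. This is the local Borg–Marchenko theorem [5], [3, §7].

**(W4)** Every $F\in H^\infty$ equals $\int A(t)e^{2izt}dt$ for a distribution $A$ supported in $[0,\infty)$, its *amplitude*. By Krein's theorem, $q\mapsto R_+^q(\cdot,0)$ is a bijection from $C^\infty[0,\infty)$ onto the Schur functions with amplitude in $C^\infty[0,\infty)$. The restrictions of $q$ and $A$ to $[0,T]$ determine each other continuously in $C^\infty[0,T]$. Their Taylor series at $0$ determine each other.

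See [6, §§3–5] and [1] for this correspondence. The smooth version follows from its formulas. One obtains $A$ from $q$ by Volterra iteration. One obtains $q(x)$ from Krein's Fredholm equation on $[0,x]$, which depends smoothly on $x$ after rescaling to $[0,1]$.

Call $F\in H^\infty$ *flat* if its amplitude is smooth on all of $\mathbb R$. Multiplication convolves amplitudes. So $FH$ is flat when $F$ is flat and $H\in H^\infty$. Its amplitude depends continuously, in $C^\infty$, on the amplitude of $F$ and on $H$ under bounded convergence.

Put $\beta_\zeta(z)=(1-z/\zeta)/(1-z/\bar\zeta)$. A *gauge* is an even function $\sigma\ge1$ that is nondecreasing in $|k|$ and unbounded.

**Lemma 1.** *For every gauge $\sigma$ there is a flat inner $S$ with $S(0)=1$, $S(-\bar z)=\overline{S(z)}$ and $|S'|\le\sigma$ on $\mathbb R$. The functions $S(z/\kappa)$, $\kappa\ge1$, have the same properties and tend to $1$ as $\kappa\to\infty$.*

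*Proof.* Take the product of the $\beta_\zeta$ with $\zeta=\pm n+i\sqrt n$, $n\ge1$, with multiplicities $m_n=\lfloor\min(n^{1/4},\sigma(n/2))\rfloor$. Splitting at $n=2|k|$ gives
$$|S'(k)|=\sum_{n,\pm}\frac{2m_n\sqrt n}{(k\mp n)^2+n}\le C\sigma(k).$$
Rescaling $z$ removes $C$.

We have $-\log|\beta_\zeta(z)|\ge2y\operatorname{Im}\zeta/|z-\bar\zeta|^2$. On the curve $y=\log(2+|k|)$, for large $|k|$, the terms with $|n-|k||\le\sqrt{|k|}$ therefore give $-\log|S|\ge c\,m_{\lfloor|k|/2\rfloor}\,y$. So $S$ decays faster than every power there. Moving the inversion contour to this curve shows that the amplitude is smooth. ∎

For a Schur function $\Theta\not\equiv1$, put $g[\Theta]=(1+\Theta)/(1-\Theta)$. Let $\mu[\Theta]$ be its Herglotz (Clark) measure, normalized by $\mu[0]=dk$. Then $\Theta$ is inner with level set $\Lambda$ exactly when $\operatorname{supp}\mu[\Theta]=\Lambda$. We record one consequence.

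**(W5)** Suppose inner functions $R_n,I_n$ converge to inner functions $R,I$, and all the products $R_nI_n$ and $RI$ have level set $\Lambda$. Then the convergence holds up to $\mathbb R$.

Indeed, $g[R_nI_n]$ converges on $\mathbb C\setminus\Lambda$, and its residues have nonzero limits. Hence $|R_n'|+|I_n'|=|(R_nI_n)'|$ is locally bounded on $\mathbb R$, uniformly in $n$.

**The real case.** We prove Theorem B simultaneously for
$$X_s^{\mathbb R}=\{q\in X_s:\ q\text{ real},\ R_\pm^q(0,\cdot)=1\},$$
and write $X_s$ for either space. In the real case potentials are real, analytic functions satisfy $F(-\bar z)=\overline{F(z)}$, inner functions equal $1$ at $0$, and measures are even. Sets of nodes, defined next, are invariant under $\zeta\mapsto-\bar\zeta$.

## 3. Darboux transformations

For a *node* $\zeta=\xi+i\eta\in\mathbb C_+$, put $\theta=\bar\zeta/\zeta$ and $c(x)=R_-^q(\zeta,x)$. Define
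$$q^\zeta=\theta\Big(q-\frac{4\eta\bar c}{1-|c|^2}\Big),\qquad
\mathfrak B=\begin{pmatrix}1&0\\0&\theta\end{pmatrix}\left[1-\frac{2i\eta}{(z-\bar\zeta)(1-|c|^2)}\begin{pmatrix}-|c|^2&c\\-\bar c&1\end{pmatrix}\right].$$
This is the classical Darboux transformation: by (2.1), $\mathfrak B$ maps solutions for $q$ to solutions for $q^\zeta$. Where $c=0$ we have $\mathfrak B=\operatorname{diag}(1,\beta_\zeta)$.

With $m_c(R)=(R-c)/(1-\bar cR)$, the Weyl functions transform by
$$m_c(\theta R_-^{q^\zeta})=\theta\,m_c(R^q_-)/\beta_\zeta,\qquad m_{\bar c}(\bar\theta R_+^{q^\zeta})=\bar\theta\beta_\zeta\,m_{\bar c}(R^q_+).\tag{3.1}$$
Indeed, these formulas describe the action of $\mathfrak B$. They produce Schur functions by the Schwarz lemma, so (W1) applies. Since $\mathfrak B$ is invertible for real $z$, a discrete spectrum is preserved.

Let $\mathcal P=\bigcap_jW^{j,1}(\mathbb R)$. The map $(q,\zeta)\mapsto q^\zeta$ is continuous on $W^{s,2}_{\rm loc}$, on $W^{s,2}(\mathbb R)$ and on $\mathcal P$. For the last two spaces, use
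$$c(x)=\int_{-\infty}^xe^{2i\zeta(x-t)}(\bar q-qc^2)\,dt.$$

The transformations commute. For distinct nodes, the product of the matrices is determined by its value at infinity and, after clearing denominators, its kernels at the nodes and their conjugates. Repeated nodes follow by continuity. So $q^D$ is defined for every finite multiset $D$ of nodes.

A symmetric $D$ preserves real potentials. It also preserves $R_\pm(0)=1$. For imaginary nodes this follows from (3.1), and a pair $\zeta,-\bar\zeta$ can be deformed to a double imaginary node.

Conjugating by the reflection gives the *right* transformation
$$q_\zeta=\bar\theta\Big(q+\frac{4\eta c}{1-|c|^2}\Big),\qquad c=R_+^q(\zeta,\cdot).$$
The mirror image of (3.1) gives $R_-^{q_\zeta}(\zeta,\cdot)=\theta\bar c$. Therefore $(q_D)^D=q$.

**Locality.** Suppose $v=p$ on $[a,b]$, and set
$$F_-(v,p)=R_-^v(\cdot,a)-R_-^p(\cdot,a),\qquad F_+(v,p)=R_+^v(\cdot,b)-R_+^p(\cdot,b).$$
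If $F_-(\zeta)=0$, the two functions $c$ agree on $[a,b]$. By (3.1), the transformation then divides $F_-$ by $\beta_\zeta$ and multiplies $F_+$ by $\beta_\zeta$, up to zero-free factors. Counting zeros with multiplicity, we get:

**(L1)** If $D$ consists of zeros of $F_-(v,p)$, then $v^D=p^D$ on $[a,b]$, and the Darboux matrices agree there.

**(L2)** If $D$ consists of zeros of $F_+(v,p)$, the same holds for $v_D$ and $p_D$. Moreover, $D$ consists of zeros of $F_-(v_D,p_D)$.

The next two lemmas hold equally, by reflection, for right transformations.

**Lemma 2.** *Let $p_n\to p$ in $W^{s,2}(\mathbb R)$, $s<\infty$. Suppose $\min_{D_n}|\zeta|\to\infty$ and $\sum_{D_n}\eta/|\zeta|^2\to0$. Then $p_n^{D_n}\to p$ in $W^{s,2}(\mathbb R)$. The products of the Darboux matrices tend to $1$, uniformly for $x\in\mathbb R$ and bounded $z$.*

*Proof.* For one step put $h=4\eta|c|^2/(1-|c|^2)$. Equation (2.1) gives $|q^\zeta|^2=|q|^2-h'$. Thus the $L^2$ norm is conserved. Integrating over $(-\infty,x)$ shows that the sum of $h(x)$ over all steps is at most $\|p_n\|_2^2$.

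For $|z|\le|\zeta|/2$,
$$\|\mathfrak B-1\|\le C\Big(\frac{|z|\eta}{|\zeta|^2}+\frac{\sqrt{\eta h}+h}{|\zeta|}\Big).$$
By Cauchy–Schwarz, the sum of these bounds tends to $0$. This proves the claim about the matrices.

Consequently the transfer matrices of $p_n^{D_n}$ converge to those of $p$, so $p$ is the only weak $L^2$ limit point. The norms converge, so the convergence is strong in $L^2$.

For $s\ge1$ we use the conserved quantities of the nonlinear Schrödinger hierarchy [9, Part I, Ch. I]. The expansion at infinity of the logarithm of the transmission coefficient contains a functional
$$\mathcal E_s(p)=\|p^{(s)}\|_2^2+\mathcal Q_s(p).$$
Here $\mathcal Q_s$ is a sum of integrals of monomials of degree $2j\ge4$ in $p,\bar p$, with $2s+2-2j$ derivatives in total.

For Schwartz $p$, the matrix $\mathfrak B$ tends to $\operatorname{diag}(1,\beta_\zeta)$ at both ends of the line. So the transmission coefficient, and hence $\mathcal E_s$, is conserved. Conservation extends to $W^{s,2}$ by continuity.

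By Gagliardo–Nirenberg, $|\mathcal Q_s(p)|\le C(\|p\|_2)(1+\|p^{(s)}\|_2^{2-1/s})$, and $\mathcal Q_s$ is $L^2$-continuous on bounded subsets of $W^{s,2}$. Hence $p_n^{D_n}$ is bounded in $W^{s,2}$, and the norm of its $s$-th derivative tends to $\|p^{(s)}\|_2$. This gives strong convergence. ∎

**Lemma 3.** *Let $|\zeta_n|\to\infty$.*

1. *If $v_n\to v$ in $C^\infty$ and $\eta_n\ge|\zeta_n|/2$, then $v_n^{\zeta_n}\to v$ in $C^\infty$.*
2. *Suppose $(v_n,p_n)\to(v,p)$ in $C^\infty\times\mathcal P$, $v_n=p_n$ on $[a,b]$, and $F_-(v_n,p_n)(\zeta_n)=0$. Then $(v_n^{\zeta_n},p_n^{\zeta_n})\to(v,p)$ in $C^\infty\times\mathcal P$.*
3. *If the $v_n$ are real, $v_n\to v$ in $W^{s,2}(a,b)$ and $\zeta_n=i\eta_n$, then $v_n^{\zeta_n}\to v$ in $W^{s,2}(a',b)$ for every $a'\in(a,b)$.*

*Proof.* Drop the index $n$. Equation (2.1) has a formal solution $i\bar v/(2\zeta)+\cdots$ in powers of $1/\zeta$, with differential polynomials in $v,\bar v$ as coefficients. Let $c_M$ be the sum of its first $M$ terms. Then $e=c-c_M$ satisfies
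$$e'=\big(2i\zeta-v(c+c_M)\big)e+O(|\zeta|^{-M}).\tag{3.2}$$

It suffices to prove $e=O(|\zeta|^{-M})$ locally uniformly, for every $M$. Indeed, (3.2) then shows that the expansion holds with all derivatives. Since $\theta(1+2i\eta/\bar\zeta)=1$, it follows that $v^\zeta-v\to0$.

Integrating (3.2) from $x-1$ gives
$$|e(x)|\le C\big(\exp(-2\eta)+|\zeta|^{-M}\big).\tag{3.3}$$
This proves part 1.

For $p$, integrate from $-\infty$ instead. This gives $\|e\|_\infty+\eta\|e\|_1=O(|\zeta|^{-M})$, and hence $p^\zeta-p\to0$ in $\mathcal P$. In part 2, the errors for $v$ and $p$ coincide at $a$. So the error for $v$ satisfies $|e(x)|\le C\exp(2\eta L)|\zeta|^{-M}$ for $|x-a|\le L$. The smaller of this bound and (3.3) is $O(|\zeta|^{-M/(L+1)})$. As $M$ is arbitrary, part 2 follows.

In part 3 we have $v^\zeta=-v+4\eta c/(1-c^2)$ and $c'=v(1-c^2)-2\eta c$. Thus, for $a\le x_0\le x$,
$$c(x)=e^{-2\eta(x-x_0)}c(x_0)+\int_{x_0}^xe^{-2\eta(x-t)}v(1-c^2)\,dt.$$
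Away from $a$, this gives $c\to0$ uniformly and $2\eta c-v\to0$ in $L^2$. If $2\eta c-v\to0$ in $W^{j,2}$ with $j\le s$, the differential equation gives $c\to0$ in $W^{j+1,2}$. If $j<s$, the integral formula then gives $2\eta c-v\to0$ in $W^{j+1,2}$ on a slightly shorter interval. Induction finishes the proof. ∎

## 4. Completing a thin right half

A *model* is a pair $(R_*,I_*)$ of inner functions such that:

* $R_*I_*$ has level set $\Lambda$;
* $I_*'$ is bounded on $\mathbb R$;
* $R_*I_*(k+iy)\to0$ as $|k|\to\infty$, for every $y>0$.

Fix a model, and write $g_*=g[R_*I_*]$ and $\mu_*=\mu[R_*I_*]$. Since $g_*(k+iy)\to1$, distant translates of $\mu_*$ converge vaguely to Lebesgue measure. So $\mathbb R$ has a partition into consecutive intervals $\Delta_j$ with $|\Delta_j|\to0$ and $\mu_*(\Delta_j)/|\Delta_j|\to1$ as $|j|\to\infty$.

Choose a gauge $\tau$ with $\tau(k+1)\le2\tau(k)$ and with $|\Delta_j|\le\tau^{-4}$ on $\Delta_j$ for large $|j|$.

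For inner $E$, let $\mathcal V(E)$ be the space of real $u\in L^1(\mathbb R)$ such that $Eu$ lies in the Hardy space $H^1$. Suppose $|E'|\le C\sigma$, where $\sigma$ is $1$, $\tau$ or $\tau^3$. Julia's lemma gives
$$|E(k+iy)-E(k)|^2\le y|E'(k)|/2.$$
So $|E|\ge1/2$ for $0\le y\le c/\sigma(k)$, and each $u\in\mathcal V(E)$ extends by reflection to $|y|<c/\sigma(k)$. The area mean value inequality, Cauchy's estimate and the $H^1$ maximal theorem give, with a smaller $c$,
$$\int\sup_{|t-k|\le c/\sigma(k)}\Big(|u(t)|+\frac{|u'(t)|}{\sigma(k)}\Big)dk\le C'\|u\|_1,\qquad |u(z)|\le C'\sigma(k)\|u\|_1\quad\text{for }|y|\le \frac c{\sigma(k)}.\tag{4.1}$$

**Lemma 4.** *Given $C$, there is $C_1$ with the following property. For each $\delta>0$, all inner $E$ sufficiently close to $I_*$ with $|E'|\le C\tau^3$ satisfy*
$$\|u\|_1\le C_1\int|u|\,d\mu_*,\qquad\Big|\int u\,d\mu_*-\int u\,dk\Big|\le\delta\|u\|_1,\qquad u\in\mathcal V(E).$$

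*Proof.* We first prove two facts about $u\in\mathcal V(I_*)$. By (4.1) with $\sigma=1$, such $u$ is analytic in a strip $|y|\le h$ and tends to zero there at infinity.

*(a) $\int u\,d\mu_*=\int u\,dk$.* The residue theorem gives
$$\int u\,d\mu_*=\operatorname{Re}\int_{\mathbb R+ih}ug_*\,dz.$$
The vertical sides can be chosen to contribute $o(1)$, since $g_*$ has uniformly bounded area integrals over unit squares centered on $\mathbb R$. The function $u(g_*-1)=2(I_*u)R_*/(1-R_*I_*)$ belongs to $H^1(\{y>h\})$, so its integral is zero.

*(b) If $u$ vanishes on $\Lambda$, then $u=0$.* Otherwise let $U$ be the Poisson integral of $\log|u|$. It is bounded above, and $\log|u(k+iy)|\le U(k+i|y|)+\log2$ in the strip. Let $n(k)$ count the points of $\Lambda$ within $h/2$ of $k$, so that $n(k)\to\infty$. Jensen's formula gives
$$(n(k)-1)\log2\le\frac1\pi\int_0^\pi U(k+he^{it})\,dt-\log|u(k)|.$$
Integrate against the Poisson kernel at $iY$, and let $Y\to\infty$. The left side tends to infinity. The right side becomes an average of $U(iY+he^{it})-U(iY)$. This is bounded by Harnack's inequality, because $\sup U-U(iY)=O(Y)$. This contradiction proves (b).

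Now let $E_n\to I_*$ with $|E_n'|\le C\tau^3$, and let $u_n\in\mathcal V(E_n)$ have norm $1$. By (4.1), a subsequence converges locally uniformly to some $u\in\mathcal V(I_*)$. Also by (4.1), and since $|\Delta_j|\tau^3\to0$,
$$\sum_{|j|>j_0}\Big|\int_{\Delta_j}\phi\,(d\mu_*-dk)\Big|\to0\quad(j_0\to\infty),$$
uniformly for $\phi=u_n$ and $\phi=|u_n|$.

With (a), this gives $\int u_n(d\mu_*-dk)\to0$. If $\int|u_n|d\mu_*\to0$, it gives $\|u\|_1=1$ and $u|_\Lambda=0$, contradicting (b). ∎

In the next two lemmas, $p\in L^1(\mathbb R)$, $\varrho=R_-^p(\cdot,a)$ and $w=\operatorname{Re}g[I\varrho]$ on $\mathbb R$.

**Lemma 5.** *Let $I,J$ be inner, and let $J$ have a zero $z_0$. Let $\mu$ be a positive locally finite measure with support $\Lambda$, with $\mu\le C\mu_*$ outside a compact set. Suppose*
$$\int u\,d\mu=\int uw\,dk\qquad\text{for all }u\in\mathcal V(IJ).\tag{4.2}$$
*Then there is an inner $R$ with $R-\varrho\in JH^\infty$ and $\mu[IR]=\mu$. It is given by*
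$$g[IR](z)=g[I\varrho](z)+\frac1{\pi i}\int\Big(\frac1{k-z}-\frac1{k-z_0}\Big)(d\mu-w\,dk).\tag{4.3}$$

*Proof.* Put $E=IJ$, $\nu=\mu-w\,dk$, and
$$\mathcal C\nu(z)=\frac1{\pi i}\int\Big(\frac1{k-z}-\frac k{1+k^2}\Big)d\nu.$$
If $z_j\in\mathbb C_+$ and $\sum\alpha_j=\sum\alpha_jE(z_j)=0$, then the real and imaginary parts of
$$\sum_j\alpha_j\frac{1-E(z_j)\overline{E(k)}}{k-z_j}$$
lie in $\mathcal V(E)$. By (4.2) and linear algebra, $\mathcal C\nu-E\,\mathcal C(\bar E\nu)$ is a linear combination of $1$ and $E$. Hence $\mathcal C\nu-\mathcal C\nu(z_0)\in EN^+$. Moreover $\operatorname{Re}\mathcal C\nu(z_0)=0$, since $|k-z_0|^{-2}\in\mathcal V(E)$.

So the right side $g$ of (4.3) has the Poisson integral of $\mu$ as its real part, and $\Theta=(g-1)/(g+1)$ is inner. The bounded function
$$\Theta-I\varrho=\frac{2(g-g[I\varrho])}{(g+1)(g[I\varrho]+1)}$$
lies in $EN^+$, hence in $EH^\infty$. Take $R=\Theta/I$.

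In the real case, $\mathcal C\nu(z_0)=\mathcal C\nu(-\bar z_0)=\overline{\mathcal C\nu(z_0)}$. This constant therefore vanishes, and $R$ is symmetric. ∎

**Lemma 6.** *Given $C$ and $\delta\in(0,1/2]$, there is an open neighborhood $\mathcal U$ of $I_*$ with the following property. Take any compact family of pairs $(I,p)$, with $I\in\mathcal U$ inner, $|I'|\le C\tau$, and $p\in L^1$. Let $J$ be inner, have a zero, satisfy $|J'|\le C\tau^3$, and be sufficiently close to $1$ (depending on the family). Then each pair admits an inner $R$ with*
$$R-\varrho\in JH^\infty,\qquad(1-\delta)\mu_*\le\mu[IR]\le(1+\delta)\mu_*,$$
*and $\mu[IR]$ satisfies (4.2). If $I_*$ is nonconstant, then $R$ is as close to $R_*$ as we wish when $\delta$ and $\mathcal U$ are small.*

*Proof.* Choose $\mathcal U$ by Lemma 4, with constant $2C$ and error $\delta/(2C_1)$.

As $J\to1$, we have $|\int u(w-1)dk|=o(1)\|u\|_1$ on $\mathcal V(IJ)$, uniformly over the family. To see this, note that $w-1$ vanishes at infinity uniformly. Locally uniform limits $u$ belong to $\mathcal V(I)$ for a limiting pair, and they satisfy
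$$\int u(w-1)\,dk=2\operatorname{Re}\int \frac{Iu\,\varrho}{1-I\varrho}\,dk=0,$$
because the last integrand is in $H^1$.

Thus the functional $u\mapsto\int uw\,dk-\int u\,d\mu_*$ has norm at most $\delta$ on $\mathcal V(IJ)\subset L^1(\mu_*)$. By Hahn–Banach it is represented by a real $f$ with $|f|\le\delta$, which we symmetrize in the real case. Apply Lemma 5 to $(1+f)\mu_*$.

Finally, let $R$ be a limit of such functions as $\delta\to0$ and $I\to I_*$. Then $g[I_*R]-g_*$ is an imaginary constant. If $I_*$ is nonconstant, both terms tend to $1$ along a sequence on which $I_*\to0$. So $R=R_*$. ∎

A *datum* is a pair $(v,p)\in C^\infty[a,\infty)\times\mathcal P$ such that $v$ and $p$ have the same Taylor series at $a$ and $I=R_+^v(\cdot,a)$ is inner. Fix a flat inner $S$, a number $\gamma>0$, and a closed convex set $\mathcal G$ of analytic functions. Define
$$\mathcal K(v,p)=\{R\text{ inner}:\ R-\varrho\in SH^\infty,\ \operatorname{supp}\mu[IR]=\Lambda,\ \mu[IR]\ge\gamma\mu_*,\ g[IR]\in\mathcal G\}.$$
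By (W4), each $R\in\mathcal K(v,p)$ is the left Weyl function at $a$ of an extension $v_R\in X_\infty$ of $v$.

**Lemma 7.** *The extensions of $v$ in $X_\infty$ form a convex set in the coordinate $g[IR_-]$, and segments are continuous in $X_\infty$. The set $\mathcal K(v,p)$ is convex in the same coordinate.*

*If $(v_t,p_t)$, $t\in[0,1]$, is a continuous path of data and every $\mathcal K(v_t,p_t)$ is nonempty, then the resulting pairs $((v_t)_R,p_t)$ form a compact connected subset of $X_\infty\times\mathcal P$.*

*Proof.* We have $(1-t)g[IR_0]+tg[IR_1]=g[IR_t]$, where
$$R_t=\frac{(1-t)R_0+tR_1-IR_0R_1}{1-I(tR_0+(1-t)R_1)}.$$
The denominator is outer, so $R_t$ is inner, and $IR_t$ has level set $\Lambda$. The amplitude of $R_t$ solves a Volterra equation. It is therefore smooth and continuous in $t$, and has the Taylor series common to the amplitudes of $R_0$ and $R_1$. Now apply (W4).

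The condition $R-\varrho\in SH^\infty$ is equivalent to the affine condition $g[IR]-g[I\varrho]\in ISN^+$. So $\mathcal K$ is convex.

The defining conditions of $\mathcal K$ pass to limits, also when $t$ varies. Writing $R=\varrho+SH$ with $|H|\le2$ shows that the amplitudes then converge in $C^\infty$. This gives compactness. Connectedness follows from an elementary fact that we will use again: *a compact metric space that maps continuously onto an interval with connected fibers is connected.* ∎

## 5. Making the right half thin

In §§5–6 fix $s<\infty$, $q\in X_s$, $b>a+2$ and $\varepsilon>0$. Put
$$O=\{v\in X_\infty:\|v-q\|_{W^{s,2}(a+1,b-1)}<\varepsilon\}.$$
Choose a real $\chi\in C_c^\infty(a-1,b+1)$ equal to $1$ near $[a,b]$. Choose a real smooth $\psi$ whose zero set is $[a,b]$. Define
$$p[v]=\chi(v+\psi),\qquad p=p[q].$$
The functions $F_\pm(v,p[v])$ are continuous up to $\mathbb R$ and have no real zeros. By (W3) they have no exponential inner factor. Their inner factors are therefore Blaschke products.

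Let $\mathbb D_r=\{|z|\le r,\ y\ge0\}$.

**Lemma 8.** *For each $\delta>0$ there are $N,r$ with the following property. If $F$ is analytic in $\mathbb C_+$, continuous up to $\mathbb R$, bounded by $2$, and within $1/r$ of $F_\pm(q,p)$ on $\mathbb D_r$, then its zeros satisfy $\sum_{|\zeta|>N}\eta/|\zeta|^2<\delta$.*

*Proof.* Fix $z_0$ with $F_\pm(q,p)(z_0)\ne0$. Writing $P$ for the Poisson integral,
$$-\sum_\zeta\log|\beta_\zeta(z_0)|\le P[\log|F|](z_0)-\log|F(z_0)|,$$
with equality for $F_\pm(q,p)$. As $r\to\infty$, the upper limit of the right side is at most its value for $F_\pm(q,p)$.

Choose $N$ so that no zero of $F_\pm(q,p)$ has modulus $N$. The terms with $|\zeta|<N$ converge, by Hurwitz's theorem. Hence the remaining sum is asymptotically at most the corresponding tail for $F_\pm(q,p)$, which is small for large $N$. Finally, $-\log|\beta_\zeta(z_0)|\asymp\eta/|\zeta|^2$ for large $\zeta$. ∎

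Let $\mathcal N$ be the set of $(v,p')\in X_\infty\times\mathcal P$ such that
$$v=p'\text{ on }[a,b-1],\qquad\|p'-p\|_{W^{s,2}(\mathbb R)}<1/r,\qquad|F_-(v,p')-F_-(q,p)|<1/r\text{ on }\mathbb D_r.$$
A finite multiset of zeros of $F_-(v,p')$ in $|\zeta|>N_0$ is called *admissible*.

**Lemma 9.** *One can choose $N_0$ and $r$ so that the following holds on $\mathcal N$. The function $F_-(v,p')$ has no zero with $|\zeta|=N_0$, and $v^D\in O$ for every admissible $D$. In the real case, also $(v^D)^{i\eta}\in O$ for all $\eta\ge N_0$.*

*Proof.* By Lemmas 8 and 2, $(p')^D$ is uniformly as close to $p$ in $W^{s,2}$ as we wish, if first $N_0$ and then $r$ is large. Now use (L1) and Lemma 3(3). Choose $N_0$ different from the moduli of the zeros of $F_-(q,p)$. ∎

Fix these $N_0,r$. Take $N_1\ge N_0$ different from the moduli of the zeros of $F_+(q,p)$. For $v\in X_s$ and $M>N_1$, let $D$ consist of all zeros of $F_+(v,p[v])$ in $N_1<|\zeta|<M$. Put
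$$\hat v=v_D,\qquad\hat p=p[v]_D.\tag{5.1}$$
For $0\le\ell<\infty$, let $\chi_\ell$ be a cutoff equal to $1$ on $[a-1-\ell,b+1+\ell]$ and supported in $(a-2-\ell,b+2+\ell)$. Its flanks are translates of fixed smooth functions. Put $\chi_\infty=1$.

**Proposition 10.** *Let $\delta_0>0$. If $N_1$ is large enough, the following hold as $v\to q$ in $X_s$ and $M\to\infty$.*

1. *Eventually, for all $\ell\in[0,\infty]$, we have $\|\chi_\ell\hat p-p\|_{W^{s,2}}<\delta_0$. Moreover, on $\mathbb D_r$ and at $x=a$,*
$$|R_-^{\hat v}-R_-^q|<\delta_0,\qquad|R_-^{\chi_\ell\hat p}-R_-^p|<\delta_0.$$
2. *$\hat p$ converges weakly in $W^{s,2}(a,b+1)$ to some $U_*$. The functions $R_-^{\hat v}(\cdot,a)$, $R_+^{\hat v}(\cdot,a)$, $R_+^{\hat v}(\cdot,b)$ converge to inner functions $R_*,I_*,Y_*$. The pair $(R_*,I_*)$ is a model, $I_*$ is nonconstant, and $Y_*'$ is bounded on $\mathbb R$.*
3. *Let $\tau$ be the gauge of this model. There is $C_0$ such that, if $v$ is near $q$ and $|\partial_kR_+^v(k,b)|=o(\tau(k))$, then $|\partial_kR_+^{\hat v}(k,b)|\le C_0\tau(k)$ for all sufficiently large $M$ (depending on $v$).*

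*Proof.* (1) Take $N_1$ large and then $v$ near $q$. By (W5) and Lemmas 8 and 2, $\hat p$ is close to $p$, and the product $\mathfrak B(z,x)$ of its Darboux matrices is close to $1$ on $\mathbb D_r\times\mathbb R$. With (L2), this proves the first two estimates.

For the third, put $x_\ell=a-1-\ell$. The potential $\chi_\ell\hat p$ has small $L^1$ norm to the left of $x_\ell$, so its function $R_-$ is small at $x_\ell$. Its transfer matrix from $x_\ell$ to $a$ is $\mathfrak B(z,a)T\,\mathfrak B(z,x_\ell)^{-1}$, where $T$ is the transfer matrix of $p[v]$. On $(x_\ell,a-1)$ we have $p[v]=0$, and propagation there only multiplies $R_-$ by $e^{2iz\ell}$. The estimate follows uniformly in $\ell$.

(2) Propagate $R_\pm^v(\cdot,b)$ to $b+1$ using $p[v]$, and call the results $G_\pm^v$. Let $J=\prod_D\beta_\zeta$. The Darboux matrices of $p[v]$ are diagonal at $b+1$, and they agree with those of $v$ on $[a,b]$. Therefore
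$$\hat p\text{ propagates }R_-^{\hat v},\ R_+^{\hat v}\text{ from any point of }[a,b]\text{ to }JG_-^v,\ G_+^v/J\text{ at }b+1.\tag{5.2}$$
By Lemma 8 and Hurwitz's theorem, $J$ tends to the product $J_*$ over all zeros of $F_+(q,p)$ with $|\zeta|>N_1$.

Any weak limit point $U_*$ of $\hat p$ propagates some Schur function at $a$ to $J_*G_-^q$. By (W3), $U_*$ is unique. Hence $R_*,I_*,Y_*$ exist, and they are obtained by propagating $J_*G_-^q$ and $G_+^q/J_*$ backward with $U_*$. They are Schur, meromorphic, and unimodular on $\mathbb R$, so they are inner.

The level set of $R_*I_*$ is that of $G_-^qG_+^q$, namely $\Lambda$. By (W2), $R_*$ vanishes at infinity on horizontal lines in $\mathbb C_+$, and $I_*$ is nonconstant.

It remains to bound derivatives. If $(t_{ij})$ is the transfer matrix of $p[v]$ from $b$ to $b+1$, then
$$G_+^v=\frac{e^{iz}t_{22}\,F_+(v,p[v])}{e^{iz}\big(t_{11}+t_{12}R_+^v(\cdot,b)\big)}.$$
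The denominator is in $H^\infty$. The factor $e^{iz}t_{22}$ is invertible in $H^\infty$: it equals $\exp\int_b^{b+1}p[v]R\,dx$, where $R$ solves the first equation in (2.1) with $R(b)=0$.

Hence $G_+^v$ is the Blaschke factor of $F_+(v,p[v])$ divided by an inner function. Write that Blaschke factor as $BJZ$, where $B$ has the zeros with $|\zeta|<N_1$ and $Z$ those with $|\zeta|\ge M$. Then
$$\big(\arg(G_+^v/J)\big)'\le\min\big(|B'|+|Z'|,\ (\arg G_+^v)'\big).\tag{5.3}$$
For $v$ near $q$, $|B'|$ is uniformly bounded on $\mathbb R$. For $v=q$ and $J=J_*$ we have $Z=1$. So (5.3) and (W2) show that $Y_*'$ and $I_*'$ are bounded.

(3) The second term in the minimum is at most $\tau$ outside a compact interval depending on $v$. On that interval, $|Z'|\le1$ for large $M$. Now apply (5.2) and (W2). ∎

For a gauge $\sigma$, let $\mathcal T(\sigma)$ be the set of $v\in X_\infty$ such that, for some $x_0$, the function $R_+^v(\cdot,x_0)$ is flat and has derivative $O(\sigma)$ on $\mathbb R$.

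**Corollary 11.** *For every gauge $\sigma$ and every $s\le\infty$, the set $\mathcal T(\sigma)$ is dense in $X_s$.*

*Proof.* It suffices to find a point of $\mathcal T(\sigma)$ in $O$. Use Proposition 10 with $v=q$ and $\delta_0<\varepsilon$. Choose $U\in C_c^\infty(a,b)$ close to $U_*$ in $L^2(a,b)$, with $\|U-q\|_{W^{s,2}(a+1,b-1)}<\varepsilon$. Choose a flat inner $S$ close to $1$ with $|S'|\le\min(\sigma,\tau)$.

Continue $U$ beyond $b$ by the smooth potential whose Weyl function is the flat function $Y_*S$. The resulting right Weyl function at $a$ is close to $I_*$. Its derivative is at most $C\tau$, with $C$ independent of these approximations. Lemma 6, with reference potential $0$ and a flat $J$, supplies a smooth left half with the required spectrum. ∎

## 6. Finitely many components near a potential

Recall that two points of a space lie in the same *quasi-component* if every locally constant function takes the same value at them.

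**Proposition 12.** *There is a neighborhood $O'$ of $q$ in $X_s$ such that $O'\cap X_\infty$ is contained in finitely many quasi-components of $O$.*

*Proof.* Let $\varphi:O\to\mathbb Z$ be locally constant. We bound the number of its values near $q$, independently of $\varphi$. For $(v,p')\in\mathcal N$, put
$$\mathcal A_d(v,p')=\{\varphi(v^D):\ D\text{ admissible},\ \#D\le d\}.$$
This is well defined by Lemma 9.

**Step 1: $\mathcal A_d$ is constant on connected subsets of $\mathcal N$.**

In the real case, deleting an imaginary node from $D$ does not change $\varphi(v^D)$. To see this, send that node to $i\infty$ and use Lemmas 9 and 3(1). So we may omit such nodes.

Fix a value $\alpha$. The condition $\alpha\in\mathcal A_d$ is open, by Hurwitz's theorem and continuity of Darboux transformations.

It is also closed. Suppose $(v_j,p_j)\to(v,p')$ in $\mathcal N$ and $\varphi(v_j^{D_j})=\alpha$ with $\#D_j\le d$. Pass to a subsequence along which every node converges or tends to infinity. The functions $F_-$ converge up to $\mathbb R$, by (W2) and (W5). So the finite limits of nodes form an admissible multiset $D$ for $(v,p')$.

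Transform first at the convergent nodes, and then apply Lemma 3(2) to each escaping node. This gives $v_j^{D_j}\to v^D$ in $X_\infty$, so $\varphi(v^D)=\alpha$. We also record:
$$\text{if some node escapes, then }\alpha\in\mathcal A_{d-1}(v,p').\tag{6.1}$$

The same argument applies to triples $(v,p',\zeta)$ with a marked zero $|\zeta|>N_0$, not imaginary in the real case. The condition that $\alpha=\varphi(v^D)$ for some admissible $D\ni\zeta$ with $\#D\le d$ is open and closed on the space of such triples.

**Step 2: the pairs $(\hat v,\hat p)$ lie in one component of $\mathcal N$.**

We first fix the parameters. Choose $\delta_0$ so small that the inequalities defining $\mathcal N$ hold in both of the following situations:

* the estimates of Proposition 10(1) hold;
* $|R_-^v(\cdot,a)-R_-^q(\cdot,a)|\le2\delta_0$ on $\mathbb D_r$, and $p'$ is supported in $[a-2,b+2]$ with $\|p'-p\|_{W^{s,2}}\le2\delta_0$.

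Proposition 10 now fixes $N_1$, the model, $\tau$ and $C_0$.

By (W5), there is a closed convex neighborhood $\mathcal G$ of $g_*$ with the following property. If $I$ and $R$ are inner, $I$ is near $I_*$, $IR$ has level set $\Lambda$, and $g[IR]\in\mathcal G$, then $|R-R_*|<\delta_0$ on $\mathbb D_r$.

Choose $\delta$ and $\mathcal U$ in Lemma 6 so small that this applies to all $I\in\mathcal U$, and that the functions supplied by the lemma have $g[IR]\in\operatorname{int}\mathcal G$. For the constant in that lemma take $C\ge33$, large enough for the derivative bounds below. Those bounds depend only on $C_0$, $\sup|Y_*'|$, $b-a$ and $\|p\|_2$.

Let $O'$ be a small open neighborhood of $q$, and let $v^0,v^1\in O'\cap\mathcal T(\sqrt\tau)$. Form $(\hat v^j,\hat p^j)$ by (5.1), with $M$ large enough for Proposition 10. The cutoffs $\chi_\ell$ join this pair within $\mathcal N$ to $(\hat v^j,P_j)$, where $P_j=\chi_0\hat p^j$. Put $P_t=(1-t)P_0+tP_1$.

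*Interpolating the right Weyl functions.* Let $Y_j=R_+^{\hat v^j}(\cdot,b)$. Factor $Y_*=B_*T_*$, where $B_*$ is a finite Blaschke product containing the zeros in a large disk with zero-free boundary, and $T_*(0)=1$. Then $T_*$ is close, up to $\mathbb R$, to the exponential factor of $Y_*$.

For small $O'$ there are corresponding factorizations $Y_j=B_jT_j$, with $B_j$ near $B_*$ and $T_j$ near $T_*$. Join $B_0$ to $B_1$ through nearby Blaschke products $B_t$ of the same degree, and set
$$Y_t(z)=B_t(z)\,T_0((1-t)z)\,T_1(tz).$$
This path is as close to $Y_*$ as we wish, and $|Y_t'|\le\sup|Y_*'|+1+C_0\tau$.

*Realizing them by smooth potentials.* Propagate $Y_t$ from $b$ to $a-2$ using $P_t$, obtaining an inner function $G_t$. Take $S$ from Lemma 1 for the gauge $\tau$. The flat function $G_t(z)S(z/\kappa)$ is the right Weyl function of a smooth potential $v_{t,\kappa}$ on $[a-2,\infty)$, which vanishes to infinite order at $a-2$.

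By (W3), the amplitude of $G_t$ agrees on $[0,b-a+2)$ with that of the flat function $R_+^{P_t}(\cdot,a-2)$. So (W4) gives $v_{t,\kappa}\to P_t$ in $C^\infty[a-2,b]$ as $\kappa\to\infty$, uniformly in $t$. For $j=0,1$ the function $G_j$ is itself flat, so also $v_{j,\kappa}\to\hat v^j$ in $C^\infty[a,\infty)$.

Define $p_{t,\kappa}$ to be $0$ to the left of $a-2$, $v_{t,\kappa}$ on $[a-2,b-1]$, and $P_t$ to the right of $b$. On $[b-1,b]$ use a fixed partition of unity. For large $\kappa_1$, follow the parameter path
$$(0,\infty)\to(0,\kappa_1)\to(1,\kappa_1)\to(1,\infty).$$
This gives a continuous path of data $(v_{t,\kappa},p_{t,\kappa})$ with $\|p_{t,\kappa}-p\|_{W^{s,2}}\le2\delta_0$. If $O'$ is small and $\kappa_1$ is large, their functions $I$ lie in $\mathcal U$. They satisfy $|I'|\le C\tau$ by (W2).

By Lemma 6, all the sets $\mathcal K$ along this path are nonempty, for $\gamma=1/2$ and a suitable flat inner function. Lemma 7 gives a connected subset of $\mathcal N$ over the path. Segments inside $\mathcal G$ join its end fibers to $(\hat v^0,P_0)$ and $(\hat v^1,P_1)$. This completes Step 2.

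**Step 3: for one fixed pair, all far zeros can be moved to infinity.**

Fix $v^0$ as above; it exists by Corollary 11. Consider the datum $(v,P_0)$ with $v=\hat v^0|_{[a,\infty)}$, and its functions $I$ and $\varrho$.

If $\eta\ge\tau(\xi)^{-3}$, then $|\beta_\zeta'(k)|\le2/|k-\zeta|\le16\tau(k)^3$. Also $\beta_\zeta\to1$ as $|\zeta|\to\infty$. Choose a flat inner $S$ with $|S'|\le\tau$, so close to $1$ that Lemma 6 applies both to $J=S$ and to $J=S\beta_\zeta\beta_{-\bar\zeta}$ for all sufficiently large such $\zeta$. Let $R^0$ be the function it supplies for $J=S$.

*Claim. There is $N_2\ge N_0$ with the following property. Let $\zeta_0=\xi+i\eta_0$ be a zero of $R^0-\varrho$ with $|\zeta_0|>N_2$. Define $\mathcal K=\mathcal K(v,P_0)$ using $S$, $\mathcal G$ and $\gamma=\min(\eta_0,1)/4$. Then for every $z=\xi+i\eta$ with $\eta\ge\eta_0$, some $R\in\mathcal K$ satisfies $R(z)=\varrho(z)$.*

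For $\eta\ge\tau(\xi)^{-3}$ this holds by the choice of $S$. So let $\eta_0\le\eta<\tau^{-3}$, where now $\tau=\tau(\xi)$. All estimates below are uniform as $|\xi|\to\infty$.

Put $\mu=\mu[IR^0]$, $\Delta=(\xi-\tau^{-2},\xi+\tau^{-2})$, and
$$K_z(k)=\frac1{\pi i}\Big(\frac1{k-z}-\frac1{k-\xi-i}\Big).$$
Since $I(\xi+i)\to0$, every Schur function $R$ satisfies
$$g[IR](z)=1+\int K_z\,d\mu[IR]+o(1).\tag{6.2}$$
Also $g[I\varrho](z)=1+o(1)$, because $\varrho$ vanishes at infinity.

Let $g_{\rm out}(z)=1+\int_{\mathbb R\setminus\Delta}K_z\,d\mu$. Intervals centered at $\xi$ of length $L\ge\tau^{-2}$ have $\mu$-measure $O(L)$. The Poisson integral of $\mu$ at $\xi+i$ is $1+o(1)$. Therefore
$$\int_{\mathbb R\setminus\Delta}|K_z|\,d\mu=O(\log\tau),\qquad\operatorname{Re}g_{\rm out}(z)=O(\eta\tau^2)+o(1)=o(1).\tag{6.3}$$
Apply (6.2) and (6.3) at $\zeta_0$, where $R^0=\varrho$. They show that $\frac1{\pi i}\int_\Delta\frac{d\mu}{k-\zeta_0}$ has real part $1+o(1)$ and imaginary part $O(\log\tau)$.

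Define
$$d\nu_0=\frac{\eta_0}{\eta}\,\frac{|k-z|^2}{|k-\zeta_0|^2}\,d\mu|_\Delta.$$
The integral $\frac1{\pi i}\int\frac{d\nu_0}{k-z}$ has the same real part, and its imaginary part is multiplied by $\eta_0/\eta\le1$. Since $|k-z|^2\le|k-\zeta_0|^2+\eta^2$, the mass of $\nu_0$ is $O(\tau^{-2})$.

Let $t\in\{\pm\frac12,\pm\frac i2\}$. On each side of $\xi$ there is a point $\lambda\in\Lambda$ at distance between $\tau^{-2}$ and $2\tau^{-2}$. Choose the side, and a mass $0\le m=O(\tau^{-2}\log\tau)$, so that $\nu=(1+\operatorname{Re}t)\nu_0+m\delta_\lambda$ satisfies
$$g_{\rm out}(z)+\frac1{\pi i}\int\frac{d\nu}{k-z}=1+t+o(1).\tag{6.4}$$
The atom adjusts the imaginary part. It changes the real part by only $O(m\eta\tau^4)=o(1)$.

We now replace $\mu|_\Delta$ by $\nu$ and restore (4.2). Apply (4.1) to $E=IS$, with $\sigma$ equal to the gauge $\tau$. For $u\in\mathcal V(IS)$ it gives
$$\int_\Delta|u|\,d\mu+\int|u|\,d\nu=O(\tau^{-1}\log\tau)\|u\|_1.$$
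Together with Lemma 4, this gives $\|u\|_1\le C'\int_{\mathbb R\setminus\Delta}|u|\,d\mu$. By Hahn–Banach there is $f$ with $\|f\|_\infty=O(\tau^{-1}\log\tau)$ such that
$$\mu'=(1+f)\mu|_{\mathbb R\setminus\Delta}+\nu$$
satisfies (4.2) with $J=S$. In the real case, make the mirror replacement on $-\Delta$ as well and take $f$ even. This changes the estimates only by $o(1)$.

We have $\mu'\ge\gamma\mu_*$, and Lemma 5 gives a function $R'$. By (4.3), $g[IR']\to g[IR^0]\in\operatorname{int}\mathcal G$ as $|\xi|\to\infty$, so $R'\in\mathcal K$. By (6.2)–(6.4), $g[IR'](z)=1+t+o(1)$.

The convex hull of these four values contains $g[I\varrho](z)$. Since $\mathcal K$ is convex, some $R\in\mathcal K$ has $g[IR](z)=g[I\varrho](z)$. Finally, $I(z)\ne0$ because $\eta<\tau^{-3}$. This proves the claim.

**Step 4: conclusion.**

Let $\alpha\in\mathcal A_d(v_{R^0},P_0)$ with $d$ minimal, and let $D$ realize $\alpha$. Suppose that $D$ contains a node $\zeta_0$ with $|\zeta_0|>N_2$. In the real case, minimality shows that $\zeta_0$ is not imaginary.

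Consider the pairs $(R,z)$ with $R\in\mathcal K$, $z$ on the vertical ray from $\zeta_0$, and $R(z)=\varrho(z)$. Over each compact segment of the ray, this set is compact and has nonempty convex fibers. So it is connected.

By the marked version of Step 1, $\alpha$ is realized by multisets of size at most $d$ that contain arbitrarily high points of the ray. Compactness of $\mathcal K$ and (6.1) give $\alpha\in\mathcal A_{d-1}(v_R,P_0)$ for some $R\in\mathcal K$. Since $\mathcal K$ is connected, Step 1 gives $\alpha\in\mathcal A_{d-1}(v_{R^0},P_0)$. This contradicts minimality.

Hence $\bigcup_d\mathcal A_d(v_{R^0},P_0)$ has at most $2^n$ elements, where $n$ is the number of zeros of $R^0-\varrho$ in $|\zeta|\le N_2$. The number $n$ does not depend on $\varphi$.

Now let $v^1\in O'\cap\mathcal T(\sqrt\tau)$. By (L2), $v^1=(\hat v^1)^D$ for a multiset $D$ that is admissible for $(\hat v^1,\hat p^1)$. Step 2 and a segment from Lemma 7 connect this pair to $(v_{R^0},P_0)$ in $\mathcal N$. By Step 1, $\varphi(v^1)$ is one of the $2^n$ values above.

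Shrink $O'$ so that $O'\cap X_\infty\subset O$. By Corollary 11, $\varphi$ takes at most $2^n$ values on $O'\cap X_\infty$. Any finite number of distinct quasi-components can be separated by a single locally constant function, so at most $2^n$ of them meet this set. ∎

## 7. Proofs of the theorems

### Proof of Theorem B, including the real case

Assume $X_s\ne\emptyset$. Then $X_\infty\ne\emptyset$, by Corollary 11.

*$X_\infty$ is locally path connected.* Let $\Omega\subset X_\infty$ be open and let $q\in\Omega$. Then $\Omega$ contains a set $O$ as in §5, for some finite Sobolev index. By Proposition 12, finitely many quasi-components of $\Omega$ cover a neighborhood of $q$. They are closed in $\Omega$, so the one containing $q$ is itself a neighborhood of $q$. Thus quasi-components of open sets are open, and hence connected. So $X_\infty$ is locally connected.

The map $q\mapsto H_q$ is continuous in the strong resolvent sense. Therefore the condition $\operatorname{spec}H_q\subset\Lambda$ is closed, and the condition that the spectrum meets a given open interval is open. In the real case, the additional conditions are relatively closed by (W5). So $X_\infty$ is a $G_\delta$ subset of $C^\infty(\mathbb R)$ and is completely metrizable. By the Mazurkiewicz–Moore–Menger theorem [11, §50], its connected open subsets are path connected.

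*$X_\infty$ is connected.* Take any element of $X_\infty$, and form the model $(R_-R_+,1)$ from its Weyl functions at $0$. Let $\tau$ be the gauge of this model. Components are open and $\mathcal T(\tau)$ is dense, so it suffices to connect two elements of $\mathcal T(\tau)$.

Let $v\in\mathcal T(\tau)$. If $R_+^v(\cdot,x_0)$ has exponential factor $e^{2iLz}$, then $v=0$ on $(x_0,x_0+L)$ by (W3), and we replace $x_0$ by $x_0+L$. Translations are continuous isospectral deformations, and so are constant phase rotations in the complex case. We may therefore assume $R_+^v(\cdot,0)=\prod\beta_\zeta$.

Apply right Darboux transformations at all its zeros in a large disk. The new potential lies in the same component: move the nodes vertically to infinity and use Lemma 3(1). Its right Weyl function at $0$ is the tail of the product. This tail is arbitrarily close to $1$, and its derivative bound $C\tau$ is unchanged. It is flat, because each function $c$ vanishes to infinite order at $0$.

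Given two such tails $I^0,I^1$, put
$$I_t(z)=I^0((1-t)z)\,I^1(tz).$$
These functions are flat, inner and close to $1$, and they satisfy $|I_t'|\le C\tau$. Their amplitudes are continuous in $t$. They define a path of data with $a=0$ and $p=0$. Lemmas 6 and 7, with no restriction from $\mathcal G$, connect the two potentials.

*Finite $s$.* Let $v_n\in X_\infty$ converge to $q$ in $X_s$; such sequences exist by Corollary 11. Take decreasing sets $O_j$ as in §5, coming from a neighborhood basis of $q$. By Proposition 12 and a diagonal argument, there is a subsequence whose tail lies in a single component of $O_j$, for each $j$. These components are path connected in $X_\infty$. Concatenating paths between consecutive terms gives a path in $X_\infty$, through the subsequence, that converges to $q$ in $X_s$.

Together with path connectedness of $X_\infty$, this gives the required paths between any two points of $X_s$.

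For local path connectedness, let $\Omega\subset X_s$ be open, and suppose that $q_n\to q\in\Omega$ with $q_n$ outside the path component of $q$ in $\Omega$. Join each $q_n$ within $\Omega$ to a smooth $v_n$, so close to it that $v_n\to q$. The construction above joins some $v_n$ to $q$ within $\Omega$, a contradiction. ∎

### Proof of Theorem A

We use the supersymmetric correspondence, as in [3, §3]. For $V\in\mathcal M(\Sigma)$, let $u_0>0$ be the ground state and put $q=u_0'/u_0$. Then
$$V=\lambda_0+q'+q^2.$$
In the variables $f_1\pm f_2$, the operator $H_q$ becomes $\begin{pmatrix}0&A^*\\A&0\end{pmatrix}$, where $A=-i(\partial_x-q)$ and $A^*A=-\partial_x^2+V-\lambda_0$. Hence $q\in X_0^{\mathbb R}$ for $\Lambda=\{\pm\sqrt{\lambda_n-\lambda_0}\}$.

Conversely, the condition $R_\pm^q(0)=1$ says that the zero mode lies in $\ker A$. So $q\mapsto\lambda_0+q'+q^2$ is a continuous bijection from $X_{m+1}^{\mathbb R}$ onto $\mathcal M_m(\Sigma)$.

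Its inverse is continuous too. Let $V_n\to V$, and normalize the ground states to have Cauchy data of length one at $0$. Every subsequential limit is a positive solution for $V$ at energy $\lambda_0$. Such a solution is a multiple of $u_0$, because $\int u_0^{-2}$ diverges at both ends of the line. So the logarithmic derivatives converge in $W^{m+1,2}_{\rm loc}$.

Part 1 now follows from the real case of Theorem B. So does part 2, since $q_t\to q$ in $L^2_{\rm loc}$ implies $q_t'+q_t^2\to q'+q^2$ in $W^{-1,2}_{\rm loc}$. ∎
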